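\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Higher Robin eigenvalues]{Faber--Krahn inequalities for higher Robin eigenvalues in Euclidean spaces and on complete Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35P15, 49Q10, 58J50}
\keywords{Robin Laplacian, higher eigenvalues, Bossel--Daners inequality, P\'olya type inequality}

\begin{abstract}
Combining the Bossel--Daners inequality with a level set argument, we prove that the union of $k$ equal balls is the only minimizer of the $k$-th Robin eigenvalue, and of the sum of the first $k$ eigenvalues, among Lipschitz sets of volume $V$ in $\R^n$, provided the boundary parameter satisfies $0<\beta\le c_n(k/V)^{1/n}$. This confirms the conjecture of Antunes, Freitas and Kennedy that equal balls are optimal for small $\beta$, and for every fixed $\beta$ once $k$ is large. The order $k^{1/n}$ is best possible. The inequalities also hold on manifolds with nonnegative Ricci curvature and Euclidean volume growth.
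\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a complete noncompact Riemannian manifold of dimension $n\ge2$ with $\Ric\ge0$ and
\[
\alpha:=\lim_{r\to\infty}\frac{|B^M_r(x_0)|}{\omega_nr^n}>0,
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$. The main example is $M=\R^n$, where $\alpha=1$. Let $\Omega\subset M$ be a bounded open set with Lipschitz boundary, not necessarily connected. Given $\beta>0$, we write $0<\lambda_{1,\beta}(\Omega)\le\lambda_{2,\beta}(\Omega)\le\cdots$ for the eigenvalues of
\begin{equation}\label{eq:robin}
\begin{cases}
-\Delta u=\lambda u, & \text{in }\Omega,\\
\partial_\nu u+\beta u=0, & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\nu$ is the exterior unit normal. The comparison set $\Omega_k^\sharp\subset\R^n$ is a union of $k$ balls with disjoint closures and common radius $r_k$, fixed by
\[
|\Omega|=\alpha|\Omega^\sharp_k|=k\alpha\omega_nr_k^n .
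\]
If $B_r$ is a Euclidean ball of radius $r$ and $\ell(r):=\lambda_{1,\beta}(B_r)$, then $\lambda_{j,\beta}(\Omega_k^\sharp)=\ell(r_k)$ for $1\le j\le k$.

In $\R^n$, the inequality $\lambda_{k,\beta}(\Omega)\ge\lambda_{k,\beta}(\Omega_k^\sharp)$ holds for all $\beta>0$ when $k=1$, by Bossel \cite{Bossel} and Daners \cite{D06} (see also \cite{BD}), and when $k=2$, by Kennedy \cite{K09}. Chen, Li and Wei \cite{CLW} proved the case $k=1$ on $M$, together with extensions of the comparison theorems of Alvino, Nitsch and Trombetti \cite{ANT}. For recent work on the two lowest eigenvalues we refer to \cite{CWZ,NTV}.

For $k\ge3$ the minimizer depends on $\beta$ in general \cite{K10}. Antunes, Freitas and Kennedy \cite{AFK} observed that the minimum of $\lambda_{k,\beta}$ at fixed volume grows at most like $k^{1/n}$, which is slower than Weyl's law. Their analysis and computations led to the following conjecture, discussed further in \cite{BFK,FK}: \emph{at fixed volume in $\R^n$, for every $k$ there is $\beta_k^*>0$ such that $k$ equal balls minimize $\lambda_{k,\beta}$ for $0<\beta\le\beta_k^*$, and $\beta_k^*\to\infty$ as $k\to\infty$.} It is a Robin counterpart of P\'olya's conjecture.

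Freitas and Kennedy \cite{FK} proved the analogous statement, with squares, within the class of unions of rectangles. For general sets, a lower bound of order $k^{1/n}$ with a nonsharp constant can be derived from the heat kernel estimates of Daners \cite{D00}. Bucur and Giacomini \cite{BG} and Nahon \cite{Nahon} established existence and structural properties of minimizers in relaxed classes. To our knowledge, a minimizer has not been identified for any $k\ge3$ and any $\beta>0$. We prove the conjecture, with the explicit constant
\[
\varepsilon_n:=\frac{10^{-4}}{n(n+1)} .
\]

\begin{thm}\label{thm:main}
Let $k\ge1$ and suppose that $\beta r_k\le\varepsilon_n$. Then
\begin{equation}\label{eq:main}
\lambda_{k,\beta}(\Omega)\ \ge\ \frac1k\sum_{j=1}^k\lambda_{j,\beta}(\Omega)\ \ge\ \lambda_{k,\beta}(\Omega_k^\sharp).
\end{equation}
Assume in addition that $M=\R^n$ or that $\partial\Omega$ is smooth. Then either of the first two terms equals the last one if and only if $M$ is isometric to $\R^n$ and $\Omega$ is a union of $k$ disjoint balls of equal radius.
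\end{thm}

Theorem \ref{thm:main} comes from an inequality for vector valued functions, whose constants do not depend on the number of components.

\begin{thm}\label{thm:vector}
Let $r>0$ satisfy $\beta r\le\varepsilon_n$, and put $\Lambda=-r\ell'(r)/n>0$. Suppose that $U\in H^1(\Omega;\R^N)$ satisfies
\begin{equation}\label{eq:sub}
\int_\Omega(U\cdot e)^2\,dV\le1\qquad\text{for every unit vector }e\in\R^N .
\end{equation}
Then
\begin{equation}\label{eq:vector}
\begin{aligned}
\int_\Omega|\nabla U|^2dV+\beta\int_{\partial\Omega}|U|^2d\mathcal H^{n-1}
\ge{}&(\ell(r)+\Lambda)\int_\Omega|U|^2dV-\Lambda\frac{|\Omega|}{\alpha|B_r|}\\
&+\frac12\int_{\{U\ne0\}}|U|^2\Big|\nabla\frac{U}{|U|}\Big|^2dV .
\end{aligned}
\end{equation}
\end{thm}

One consequence is a sharp bound for the counting function.

\begin{cor}\label{cor:count}
If $\beta r\le\varepsilon_n$, then \eqref{eq:robin} has at most $|\Omega|/(\alpha|B_r|)$ eigenvalues in $(0,\ell(r)]$, counted with multiplicity.
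\end{cor}

Now take $M=\R^n$ and fix $V>0$. Let $\lambda^*_{k,\beta}$ be the infimum of $\lambda_{k,\beta}$ over bounded Lipschitz open sets of volume $V$. Let $\beta_k^*$ be the supremum of all $b\ge0$ such that $k$ equal balls attain $\lambda_{k,\beta}^*$ for every $\beta\in(0,b]$.

\begin{thm}\label{thm:threshold}
There is a constant $C_n$, depending only on $n$, such that
\begin{equation}\label{eq:threshold}
\varepsilon_n\Big(\frac{k\omega_n}{V}\Big)^{1/n}\le\beta_k^*\le C_n\Big(\frac{k\omega_n}{V}\Big)^{1/n},
\end{equation}
where the lower bound holds for all $k\ge1$ and the upper bound for $k\ge n+1$. For every fixed $\beta>0$, as $k\to\infty$,
\begin{equation}\label{eq:asymp}
\lambda_{k,\beta}^*=n\beta\Big(\frac{k\omega_n}{V}\Big)^{1/n}-\frac{n\beta^2}{n+2}+O(k^{-1/n}).
\end{equation}
\end{thm}

\begin{rem}
The constant $\varepsilon_n$ has not been optimized. We do not determine the value of $\beta_k^*$. Nor do we prove that equal balls fail to be optimal for every $\beta>\beta_k^*$, as is also expected in \cite{FK}; we obtain this only above the upper bound in \eqref{eq:threshold}. That upper bound uses a competitor from \cite{AFK}.
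\end{rem}

In \cite{ANT,CLW}, the Robin boundary is counted as part of the perimeter of each level set. The isoperimetric and Cauchy--Schwarz inequalities then give a differential inequality for the distribution function. Our argument for the angle between $U$ and a fixed direction is similar, with the Bossel--Daners inequality in the role of the isoperimetric inequality. The resulting differential inequality forces a gap in the distribution of the angle, and this gap isolates a piece that carries essentially one state.

Two ideas are borrowed. The map $U/|U|$, and the fact that \eqref{eq:sub} limits its concentration near a direction, were used by Lee, Oveis Gharan and Trevisan \cite{LOT} for higher order Cheeger inequalities on graphs. Passing to a subset that cannot be improved by removing a part of it follows Bucur's method of shape subsolutions \cite{Bucur}.

Section \ref{sec:pre} collects facts on the Bossel--Daners inequality, weighted perimeters and Euclidean balls. Section \ref{sec:lem} contains the level set estimates. Theorems \ref{thm:main} and \ref{thm:vector} and Corollary \ref{cor:count} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:threshold} in Section \ref{sec:thr}.

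\section{Preliminaries}\label{sec:pre}

\subsection{The Bossel--Daners inequality}
For a measurable set $A\subset M$ put $v(A)=|A|/(\alpha\omega_n)$. By \cite[Theorem 1.5]{CLW}, every bounded connected open set $D\subset M$ with smooth boundary satisfies
\begin{equation}\label{eq:BD}
\lambda_{1,\beta}(D)\ge\ell\big(v(D)^{1/n}\big),
\end{equation}
with equality only if $M$ is isometric to $\R^n$ and $D$ is a ball. In $\R^n$, the inequality and its equality case hold for Lipschitz $D$ as well \cite{BD}. Since $\ell$ is decreasing (see \eqref{eq:q} below), \eqref{eq:BD} remains true for disconnected $D$.

\subsection{Weighted perimeter}
We use the standard theory of $BV$ functions \cite{AFP,Maggi}; see \cite{MPPP} for manifolds. All sets below lie in a fixed compact subset of $M$. For a smooth positive function $w$ on $M$, set
\[
P_w(A)=\int_M w^2\,d|D\mathbf 1_A| ,
\]
with the value $+\infty$ if $A$ has infinite perimeter. This functional is lower semicontinuous under $L^1$ convergence, and $P_w(\Omega)=\int_{\partial\Omega}w^2d\mathcal H^{n-1}$.

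A bounded set $A$ of finite perimeter is the $L^1$ limit of uniformly bounded smooth open sets $A_i$ whose perimeters converge to that of $A$. Then $|D\mathbf 1_{A_i}|\to|D\mathbf 1_A|$ weakly, so $P_w(A_i)\to P_w(A)$. Using $w$ as a test function on $A_i$ and passing to the limit in \eqref{eq:BD}, we get, if $|A|>0$,
\begin{equation}\label{eq:BDw}
\int_A|\nabla w|^2dV+\beta P_w(A)\ge\ell\big(v(A)^{1/n}\big)\int_Aw^2dV .
\end{equation}

Next let $F$ be a bounded set of finite perimeter, let $f$ be locally Lipschitz, and put $F_t=F\cap\{f>t\}$. For real numbers $a<b$,
\begin{equation}\label{eq:cut}
\int_a^b\big[P_w(F_t)+P_w(F\setminus F_t)-P_w(F)\big]dt\le2\int_{F\cap\{a<f<b\}}w^2|\nabla f|\,dV .
\end{equation}
Indeed, let $\chi=\min\{(f-a)_+,b-a\}$. The coarea formula and the product rule give
\[
\int_a^bP_w(F_t)\,dt=\int w^2d|D(\chi\mathbf 1_F)|\le\int w^2\chi\,d|D\mathbf 1_F|+\int_Fw^2|\nabla\chi|\,dV .
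\]
The same estimate holds for $\int_a^bP_w(F\setminus F_t)\,dt$ with $b-a-\chi$ in place of $\chi$. Adding the two gives \eqref{eq:cut}.

\subsection{The first eigenvalue of Euclidean balls}
Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{n/2-1}$. The number $X=r^2\ell(r)\in(0,j_1^2)$ is determined by
\begin{equation}\label{eq:bessel}
\beta r=\frac{\sqrt X\,J_{n/2}(\sqrt X)}{J_{n/2-1}(\sqrt X)}=2\sum_{i\ge1}a_i,\qquad a_i=\frac{X}{j_i^2-X}.
\end{equation}
The second equality is the Mittag-Leffler expansion \cite[\S15.41]{Watson}, and letting $X\to0$ in it gives $\sum j_i^{-2}=1/(2n)$. Write $S_p=\sum a_i^p$, so that $0<a_i\le S_1=\beta r/2$. Since $a_i=Xj_i^{-2}(1+a_i)$, we find
\begin{equation}\label{eq:ell}
\frac{n\beta}{r(1+\beta r/2)}\le\ell(r)\le\frac{n\beta}r .
\end{equation}
From $X\,da_i/dX=a_i(1+a_i)$ we obtain
\[
\sigma:=\frac{d\ln r}{d\ln X}=1+\frac{S_2}{S_1}\in\Big[1,1+\frac{\beta r}2\Big],\qquad
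\frac{d\sigma}{d\ln X}\le\frac{S_2+2S_3}{S_1}\le S_1+2S_1^2 .
\]
The function $q(r):=-r\ell'(r)/\ell(r)$ equals $2-1/\sigma$, and $rq'=\sigma^{-3}\,d\sigma/d\ln X$. Therefore
\begin{equation}\label{eq:q}
1\le q(r)\le1+\frac{\beta r}2\quad\text{for all }r>0,\qquad rq'(r)\le1\quad\text{if }\beta r\le1 .
\end{equation}

\section{Some lemmas}\label{sec:lem}

In this section we assume $0<\beta\le\varepsilon_n$ and write
\[
\Lambda=-\frac{\ell'(1)}n=\frac{q(1)\ell(1)}n,\qquad\mu=\ell(1)+\Lambda,\qquad\gamma=\frac n{n+1}.
\]
By \eqref{eq:ell} and \eqref{eq:q},
\begin{equation}\label{eq:const}
\Lambda\ge\frac{\ell(1)}n\ge0.99\,\beta,\qquad\mu\le(n+2)\beta .
\end{equation}

\begin{lem}\label{lem:ball}
For all $r>0$,
\begin{equation}\label{eq:tangent}
\ell(r)\ge\mu-\Lambda r^n,\qquad\text{with equality only for }r=1 .
\end{equation}
Moreover, the function $\Gamma(s,r)=s(\ell(r)-\mu)+\Lambda r^n$ satisfies
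\begin{align}
\Gamma(s,r)&\ge-(n+2)\beta\,(s-1)_+&&\text{for }s\ge0,\label{eq:G1}\\
\Gamma(s,r)&\ge\tfrac14\beta s^\gamma&&\text{for }0\le s\le\tfrac23 .\label{eq:G2}
\end{align}
\end{lem}

\begin{proof}
We have $-d\ell/d(r^n)=q\ell/(nr^n)$. By \eqref{eq:q}, the derivative of the logarithm of this quantity with respect to $\ln r$ is $rq'/q-q-n<0$ for $r\le1/\beta$. So $\ell$ is a strictly convex function of $r^n$ in this range, and \eqref{eq:tangent} is the comparison with its tangent line at $r=1$. For $r>1/\beta>2$ we have $\Lambda r^n>(n+1)\Lambda\ge\mu$, and \eqref{eq:tangent} is trivial.

If $s\le1$, then \eqref{eq:tangent} gives
\begin{equation}\label{eq:G3}
\Gamma(s,r)\ge(1-s)\Lambda r^n\ge0 .
\end{equation}
If $s\ge1$, it gives $\Gamma(s,r)\ge(s-1)(\ell(r)-\mu)\ge-\mu(s-1)$. This proves \eqref{eq:G1}.

Let $s\le2/3$. For $r\ge1$, \eqref{eq:G3} and \eqref{eq:const} yield $\Gamma\ge\Lambda/3\ge\beta/4$. For $r\le1$ we have $\ell(r)\ge\ell(1)/r$, because $q\ge1$. By \eqref{eq:q} and the arithmetic-geometric mean inequality,
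\[
\frac{n\,\Gamma(s,r)}{\ell(1)}\ge\frac{ns}r+r^n-\Big(n+1+\frac\beta2\Big)s\ge(n+1)(s^\gamma-s)-\frac\beta2s .
\]
Since $(n+1)(1-s^{1/(n+1)})\ge1-s\ge1/3$ and $s\le s^\gamma$, the right side is at least $(\frac13-\frac\beta2)s^\gamma$. Now \eqref{eq:const} gives \eqref{eq:G2}.
\end{proof}

For the rest of the section, let $U:M\to\R^N$ be a smooth map that vanishes nowhere and satisfies \eqref{eq:sub}. Set $w=|U|$ and $\Theta=U/w$, so that
\begin{equation}\label{eq:split}
|\nabla U|^2=|\nabla w|^2+w^2|\nabla\Theta|^2 .
\end{equation}
We use the two measures
\[
m(A)=\int_Aw^2dV,\qquad E(A)=\int_A|\nabla\Theta|^2dm .
\]
Fix $\delta>0$ and define, for measurable $A\subset\Omega$,
\begin{equation}\label{eq:J}
\J(A)=\int_A|\nabla w|^2dV+\beta P_w(A)+\frac12E(A)-\mu\,m(A)+(\Lambda+\delta)v(A).
\end{equation}
By \eqref{eq:BDw} and Lemma \ref{lem:ball},
\begin{align}
\J(A)&\ge\tfrac12E(A)-(n+2)\beta\,(m(A)-1)_++\delta v(A)&&\text{for all }A,\label{eq:J1}\\
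\J(A)&\ge\tfrac12E(A)+\tfrac14\beta\,m(A)^\gamma&&\text{if }m(A)\le\tfrac23 .\label{eq:J2}
\end{align}
The weight $w$ has a positive lower bound on $\overline\Omega$, so a minimizing sequence for $\J$ has bounded perimeters. By compactness and lower semicontinuity, $\J$ has a minimizer $F$ among the measurable subsets of $\Omega$. We fix such an $F$.

\begin{lem}\label{lem:remove}
For every locally Lipschitz function $f$ and all real $a<b$,
\begin{equation}\label{eq:remove}
\int_a^b\J(F\cap\{f>t\})\,dt\le2\beta\int_{F\cap\{a<f<b\}}|\nabla f|\,dm .
\end{equation}
\end{lem}

\begin{proof}
Put $F_t=F\cap\{f>t\}$. Every term of $\J$ except the perimeter is additive, so
\[
\J(F_t)+\J(F\setminus F_t)=\J(F)+\beta\big[P_w(F_t)+P_w(F\setminus F_t)-P_w(F)\big].
\]
By minimality, $\J(F\setminus F_t)\ge\J(F)$. Integrate in $t$ and apply \eqref{eq:cut}.
\end{proof}

The next lemma is the central step.

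\begin{lem}\label{lem:gap}
Let $\theta$ be a locally Lipschitz function with $|\nabla\theta|\le|\nabla\Theta|$ almost everywhere, let $c\in\R$, and put $A_t=F\cap\{|\theta-c|<t\}$. If $m(A_{\pi/24})\le2/3$, then $m(A_t)=0$ for some $t>0$.
\end{lem}

\begin{proof}
Let $\tau=\pi/24$, and consider on $(0,\tau)$ the nondecreasing functions
\[
x(t)=m(A_t),\qquad y(t)=\frac{E(A_t)}{2\beta}.
\]
Apply Lemma \ref{lem:remove} to $f=-|\theta-c|$ on the interval $(-t,-s)$, where $0<s<t<\tau$. We estimate the left side by \eqref{eq:J2} and the right side by the Cauchy--Schwarz inequality, and obtain
\[
(t-s)\Big(y(s)+\frac14x(s)^\gamma\Big)\le2\sqrt{2\beta\,(x(t)-x(s))\,(y(t)-y(s))}.
\]
Hence
\begin{equation}\label{eq:ode}
\Big(y+\frac14x^\gamma\Big)^2\le8\beta\,x'y'\qquad\text{almost everywhere in }(0,\tau).
\end{equation}

Suppose that $x>0$ on $(0,\tau)$. Then $y'>0$ almost everywhere, so $y>0$ on $(0,\tau)$ as well. Let $p=1+\frac1{2n}$. Since $x\le1$, the quantity $y+\frac14x^\gamma$ is at least $x^\gamma(y+\frac14)$. It is also at least $y$. Thus \eqref{eq:ode} implies
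\[
1\le8\beta\cdot\frac{x'}{x^{\gamma p}}\cdot\frac{y'}{y^{2-p}(y+\frac14)^p}.
\]
Take square roots, integrate over $(0,\tau)$ and use the Cauchy--Schwarz inequality. The integral of the derivative of a nondecreasing function does not exceed its increment, so
\[
\tau^2\le8\beta\int_0^1\frac{d\xi}{\xi^{\gamma p}}\int_0^\infty\frac{d\eta}{\eta^{2-p}(\eta+\frac14)^p}.
\]
The first integral is $2(n+1)$, because $\gamma p=\frac{2n+1}{2n+2}$. The second is $8n$, because $\frac4{p-1}\big(\eta/(\eta+\frac14)\big)^{p-1}$ is a primitive of the integrand. It follows that
\[
\tau^2\le128\,n(n+1)\beta\le0.0128 .
\]
This is false, since $\tau^2>0.017$.
\end{proof}

\begin{lem}\label{lem:piece}
Let $A\subset F$ satisfy $0<m(A)\le4/3$. Suppose there is a locally Lipschitz function $\chi$ such that $\chi=\mathbf 1_A$ and $\nabla\chi=0$ almost everywhere in $F$. Then
\begin{equation}\label{eq:piece}
\J(A)\le0\qquad\text{and}\qquad m(A)-1\le512\,E(A).
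\end{equation}
\end{lem}

\begin{proof}
The first inequality is \eqref{eq:remove} with $f=\chi$ and $(a,b)=(0,1)$.

For the second, we derive a Poincar\'e inequality on $A$ by Cheeger's argument \cite{Cheeger}. Let $h$ be smooth, and let $h_0$ be a median of $h$ on $A$ with respect to $m$. Take $f=\chi\,(h-h_0)_+^2$. For $t>0$ the set $F\cap\{f>t\}$ has $m$-measure at most $m(A)/2\le2/3$. By \eqref{eq:J2},
\[
\J(F\cap\{f>t\})\ge\tfrac14\beta\,m(F\cap\{f>t\}).
\]
Lemma \ref{lem:remove} with $a=0$ and $b>\sup_Ff$ now gives
\[
\frac14\int_A(h-h_0)_+^2\,dm\le4\int_A(h-h_0)_+|\nabla h|\,dm .
\]
Hence $\int_A(h-h_0)_+^2dm\le256\int_{A\cap\{h>h_0\}}|\nabla h|^2dm$. Add the corresponding estimate for $(h_0-h)_+$. If $\bar h$ denotes the $m$-average of $h$ over $A$, we conclude that
\begin{equation}\label{eq:poincare}
\int_A(h-\bar h)^2dm\le\int_A(h-h_0)^2dm\le256\int_A|\nabla h|^2dm .
\end{equation}

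Consider the matrix
\[
S=\int_A\Theta\otimes\Theta\,dm=\int_AU\otimes U\,dV .
\]
By \eqref{eq:sub} we have $0\le S\le I$, so $\tr S^2\le\tr S=m(A)$. Since $|\Theta|=1$,
\[
\sum_{i,j}(\Theta_i\Theta_j)^2=1,\qquad\sum_{i,j}|\nabla(\Theta_i\Theta_j)|^2=2|\nabla\Theta|^2 .
\]
Summing \eqref{eq:poincare} over the functions $h=\Theta_i\Theta_j$, we arrive at
\[
m(A)-1\le m(A)-\frac{\tr S^2}{m(A)}\le512\,E(A).\qedhere
\]
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:vector}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:vector}]
Replace $g$, $\beta$ and $U$ by $r^{-2}g$, $\beta r$ and $r^{n/2}U$. This preserves the hypotheses and the value of $\alpha$, and it multiplies both sides of \eqref{eq:vector} by $r^2$. So we may assume that $r=1$ and $\beta\le\varepsilon_n$.

Suppose first that $U$ is smooth on $M$ and vanishes nowhere. By \eqref{eq:split}, the left side of \eqref{eq:vector} minus the right side equals $\J(\Omega)-\delta v(\Omega)$. If \eqref{eq:vector} fails, we can therefore choose $\delta>0$ so that $\J(\Omega)<0$. The minimizer $F$ then satisfies $\J(F)<0$, and in particular $|F|>0$.

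Pick a point $z$ such that every neighborhood of $z$ meets $F$ in a set of positive measure. Put
\[
e=\Theta(z),\qquad\theta=\arccos|\Theta\cdot e| .
\]
Thus $\theta$ is the distance between the lines $\R\Theta$ and $\R e$ in real projective space. It is locally Lipschitz, and $|\nabla\theta|\le|\nabla\Theta|$ almost everywhere. By \eqref{eq:sub},
\[
\frac34\,m\big(F\cap\{\theta<\pi/6\}\big)\le\int_F\cos^2\theta\,dm=\int_F(U\cdot e)^2dV\le1 .
\]
Hence one of the disjoint sets $F\cap\{0<\theta<\pi/12\}$ and $F\cap\{\pi/12<\theta<\pi/6\}$ has $m$-measure at most $2/3$. Lemma \ref{lem:gap} provides $c\in\{\pi/24,\pi/8\}$ and $t>0$ with
\[
m\big(F\cap\{|\theta-c|<t\}\big)=0 .
\]

Let $A=F\cap\{\theta<c\}$. Then $m(A)\le4/3$, and $m(A)>0$ because $\theta$ is continuous and $\theta(z)=0$. Let $\chi$ be a Lipschitz function of $\theta$ that equals $1$ for $\theta\le c-t/2$ and $0$ for $\theta\ge c+t/2$. Then $\chi=\mathbf 1_A$ and $\nabla\chi=0$ almost everywhere in $F$, so Lemma \ref{lem:piece} applies. Combining \eqref{eq:piece} with \eqref{eq:J1}, we get
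\[
0\ge\J(A)\ge\Big(\frac12-512(n+2)\beta\Big)E(A)+\delta v(A)>0,
\]
since $512(n+2)\varepsilon_n<1/2$. This contradiction proves \eqref{eq:vector} for smooth nowhere vanishing maps.

Now let $U\in H^1(\Omega;\R^N)$ satisfy \eqref{eq:sub}. As $\Omega$ is Lipschitz, there are smooth maps $U_i:M\to\R^N$ converging to $U$ in $H^1(\Omega)$, and their traces converge in $L^2(\partial\Omega)$. Passing to a subsequence, we may assume that $U_i$ and $\nabla U_i$ converge almost everywhere. The maps $(U_i,1/i)$ take values in $\R^{N+1}\setminus\{0\}$, and their Gram matrices converge to that of $(U,0)$. So there are positive numbers $c_i\to1$ such that $c_i(U_i,1/i)$ satisfies \eqref{eq:sub}. Apply \eqref{eq:vector} to these maps and let $i\to\infty$, using Fatou's lemma on $\{U\ne0\}$ for the last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After rescaling, $r_k=1$ and $v(\Omega)=k$. Choose an orthonormal basis of eigenfunctions $u_1,u_2,\dots$, ordered by increasing eigenvalue, each supported in a single component of $\Omega$. The map $U=(u_1,\dots,u_k)$ satisfies \eqref{eq:sub}, and $\int_\Omega|U|^2dV=k$. Theorem \ref{thm:vector} with $r=1$ gives
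\begin{equation}\label{eq:sum}
\sum_{j=1}^k\lambda_{j,\beta}(\Omega)\ge k\,\ell(1)+\frac12\int_{\{U\ne0\}}|U|^2\Big|\nabla\frac U{|U|}\Big|^2dV .
\end{equation}
This proves \eqref{eq:main}.

If either of the first two terms in \eqref{eq:main} equals the last, then $\sum_{j\le k}\lambda_{j,\beta}(\Omega)=k\ell(1)$, and the integral in \eqref{eq:sum} vanishes. Let $D$ be a component of $\Omega$ that supports one of $u_1,\dots,u_k$. The first eigenvalue of $D$ is simple, so its first eigenfunction, which has no zero in $D$, is among $u_1,\dots,u_k$. Hence $U\ne0$ throughout $D$, and $U/|U|$ is constant there. By orthogonality, $D$ supports exactly one of these functions.

It follows that there are distinct components $D_1,\dots,D_k$ with $\lambda_{j,\beta}(\Omega)=\lambda_{1,\beta}(D_j)$. By \eqref{eq:BD} and \eqref{eq:tangent},
\[
k\ell(1)=\sum_{j=1}^k\lambda_{1,\beta}(D_j)\ge\sum_{j=1}^k\ell\big(v(D_j)^{1/n}\big)\ge k\mu-\Lambda\sum_{j=1}^kv(D_j)\ge k\mu-\Lambda k=k\ell(1).
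\]
All these inequalities are thus equalities. The last shows that $\Omega$ has no other component, and the middle one that $v(D_j)=1$ for each $j$. The first shows that $M$ is isometric to $\R^n$ and that each $D_j$ is a ball. The converse is immediate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Suppose that $\lambda_{k,\beta}(\Omega)\le\ell(r)$. Applying Theorem \ref{thm:vector} to the first $k$ orthonormal eigenfunctions, we find
\[
k\ell(r)\ge k(\ell(r)+\Lambda)-\Lambda\frac{|\Omega|}{\alpha|B_r|}.
\]
Since $\Lambda>0$, this says that $k\le|\Omega|/(\alpha|B_r|)$.
\end{proof}

\section{Proof of Theorem \ref{thm:threshold}}\label{sec:thr}

Here $r_k=(V/(k\omega_n))^{1/n}$, and the lower bound in \eqref{eq:threshold} restates Theorem \ref{thm:main}. For fixed $\beta$ and all large $k$ we have $\beta r_k\le\varepsilon_n$, so that $\lambda_{k,\beta}^*=\ell(r_k)$. The Taylor expansion of \eqref{eq:bessel} at $X=0$ reads
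\[
\beta r=\frac Xn+\frac{X^2}{n^2(n+2)}+O(X^3).
\]
Inverting it gives $\ell(r)=n\beta/r-n\beta^2/(n+2)+O(r)$ as $r\to0$, which proves \eqref{eq:asymp}.

For the upper bound, rescale so that $r_k=1$, and let $\lambda_j^D$ denote Dirichlet eigenvalues. Recall that $\lambda_2^D(B_1)=\lambda_{n+1}^D(B_1)$. We claim that
\begin{equation}\label{eq:ratio}
\frac{\lambda^D_{2}(B_1)}{\lambda^D_1(B_1)}<(n+1)^{2/n}.
\end{equation}
For $n=2$ the ratio is $2.538\ldots<3$. For $n\ge3$ it is at most $1+4/n$, by the Payne--P\'olya--Weinberger inequality \cite{PPW,Thompson}. The inequality $(1+4/n)^{n/2}<n+1$ is checked directly for $3\le n\le6$, and for $n\ge7$ its left side is less than $\exp(2)<8$. This proves \eqref{eq:ratio}.

By \eqref{eq:ratio} we can choose $R$, depending only on $n$, with $R^n<n+1$ and $\lambda_{n+1}^D(B_R)<\lambda_1^D(B_1)$. By \eqref{eq:bessel}, $\lambda_{1,\beta}(B_1)$ increases to $\lambda_1^D(B_1)$ as $\beta\to\infty$. So there is $C_n$ such that
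\[
\lambda_{n+1,\beta}(B_R)\le\lambda^D_{n+1}(B_R)<\lambda_{1,\beta}(B_1)\qquad\text{for }\beta\ge C_n .
\]
For $k\ge n+1$, let $G$ be the union of one ball of radius $R$ and $k-n-1$ unit balls, all with disjoint closures. Then $\lambda_{k,\beta}(G)\le\lambda_{1,\beta}(B_1)$ and $|G|<k\omega_n$. Choose $t>1$ with $|tG|=k\omega_n$. The min-max principle gives
\[
\lambda_{k,\beta}(tG)\le t^{-1}\lambda_{k,\beta}(G)<\lambda_{1,\beta}(B_1).
\]
Hence $k$ equal balls are not optimal when $\beta r_k\ge C_n$, and the upper bound in \eqref{eq:threshold} follows. \qed

\begin{thebibliography}{99}

\bibitem{ANT} A. Alvino, C. Nitsch and C. Trombetti, \emph{A Talenti comparison result for solutions to elliptic problems with Robin boundary conditions}, Comm. Pure Appl. Math. 76 (2023), 585--603.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford Univ. Press, 2000.

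\bibitem{AFK} P. R. S. Antunes, P. Freitas and J. B. Kennedy, \emph{Asymptotic behaviour and numerical approximation of optimal eigenvalues of the Robin Laplacian}, ESAIM Control Optim. Calc. Var. 19 (2013), 438--459.

\bibitem{Bossel} M.-H. Bossel, \emph{Membranes \'elastiquement li\'ees inhomog\`enes ou sur une surface: une nouvelle extension du th\'eor\`eme isop\'erim\'etrique de Rayleigh--Faber--Krahn}, Z. Angew. Math. Phys. 39 (1988), 733--742.

\bibitem{Bucur} D. Bucur, \emph{Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian}, Arch. Ration. Mech. Anal. 206 (2012), 1073--1083.

\bibitem{BD} D. Bucur and D. Daners, \emph{An alternative approach to the Faber--Krahn inequality for Robin problems}, Calc. Var. Partial Differential Equations 37 (2010), 75--86.

\bibitem{BFK} D. Bucur, P. Freitas and J. B. Kennedy, \emph{The Robin problem}, in: Shape Optimization and Spectral Theory (A. Henrot, ed.), De Gruyter Open, 2017, 78--119.

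\bibitem{BG} D. Bucur and A. Giacomini, \emph{Minimization of the $k$-th eigenvalue of the Robin-Laplacian}, J. Funct. Anal. 277 (2019), 643--687.

\bibitem{Cheeger} J. Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, in: Problems in Analysis, Princeton Univ. Press, 1970, 195--199.

\bibitem{CLW} D. Chen, H. Li and Y. Wei, \emph{Comparison results for solutions of Poisson equations with Robin boundary on complete Riemannian manifolds}, Internat. J. Math. 34 (2023). Theorem numbers refer to the arXiv version of October 2021.

\bibitem{CWZ} D. Chen, K. Wang and A. Zhu, \emph{Faber Krahn inequality of Robin eigenvalue of the weighted Laplacian}, arXiv:2607.06947.

\bibitem{D00} D. Daners, \emph{Heat kernel estimates for operators with boundary conditions}, Math. Nachr. 217 (2000), 13--41.

\bibitem{D06} D. Daners, \emph{A Faber--Krahn inequality for Robin problems in any space dimension}, Math. Ann. 335 (2006), 767--785.

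\bibitem{FK} P. Freitas and J. B. Kennedy, \emph{Extremal domains and P\'olya-type inequalities for the Robin Laplacian on rectangles and unions of rectangles}, Int. Math. Res. Not. IMRN (2021), 13730--13782.

\bibitem{K09} J. B. Kennedy, \emph{An isoperimetric inequality for the second eigenvalue of the Laplacian with Robin boundary conditions}, Proc. Amer. Math. Soc. 137 (2009), 627--633.

\bibitem{K10} J. B. Kennedy, \emph{On the isoperimetric problem for the higher eigenvalues of the Robin and Wentzell Laplacians}, Z. Angew. Math. Phys. 61 (2010), 781--792.

\bibitem{LOT} J. R. Lee, S. Oveis Gharan and L. Trevisan, \emph{Multiway spectral partitioning and higher-order Cheeger inequalities}, J. ACM 61 (2014), Art. 37.

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge Univ. Press, 2012.

\bibitem{MPPP} M. Miranda Jr., D. Pallara, F. Paronetto and M. Preunkert, \emph{Heat semigroup and functions of bounded variation on Riemannian manifolds}, J. Reine Angew. Math. 613 (2007), 99--119.

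\bibitem{Nahon} M. Nahon, \emph{Existence and regularity of optimal shapes for spectral functionals with Robin boundary conditions}, J. Differential Equations 335 (2022), 69--102.

\bibitem{NTV} C. Nitsch, C. Trombetti and F. Villone, \emph{A quantitative Robin Faber--Krahn inequality in terms of eigenfunction distance}, arXiv:2610.28032.

\bibitem{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956), 289--298.

\bibitem{Thompson} C. J. Thompson, \emph{On the ratio of consecutive eigenvalues in $N$-dimensions}, Stud. Appl. Math. 48 (1969), 281--283.

\bibitem{Watson} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge Univ. Press, 1944.

\end{thebibliography}

\end{document}
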